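\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=.9in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{conv}[thrm]{Convention}

\newcommand{\vol}{\, Vol_{\theta}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that on a compact strictly pseudoconvex pseudohermitian three-manifold the Lichnerowicz condition implies the critical Sobolev inequality with the constants of the standard sphere, as well as the CR analogue of Bishop's volume bound. The sphere is the only such manifold which has a non-constant extremal function or the maximal volume. We assume neither that the torsion vanishes nor that the CR-Paneitz operator is non-negative. We also show that in every higher dimension the corresponding Sobolev inequality, which is known for vanishing torsion, is false.
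\end{abstract}

\title[Sharp Sobolev and volume inequalities on a CR manifold]{Sharp Sobolev and volume inequalities on a three-dimensional CR manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A positive lower bound on the Ricci curvature of a compact Riemannian manifold leads to several sharp comparisons with the round sphere. The theorems of Lichnerowicz and Obata concern the first eigenvalue, and the theorem of Bishop concerns the volume. Both estimates are contained in the sharp Sobolev inequality of Ilias \cite{Il}, see also \cite{BV}. The first is obtained from functions close to a constant and the second from functions concentrating at a point.

On a pseudohermitian manifold of dimension $2n+1$ the role of the Ricci bound is played by the \emph{Lichnerowicz condition}
\begin{equation}\label{lich}
R_{\alpha\bar\beta}Z^\alpha Z^{\bar\beta}+(n+1)\re\big(iA_{\alpha\beta}Z^\alpha Z^\beta\big)\ \geq\ k|Z|^2,\qquad Z\in T^{1,0}M,
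\end{equation}
on the Webster Ricci tensor and the torsion, where $k$ is a positive constant. In the real notation of \cite{IV} it reads $Ric(X,X)+4A(X,JX)\ge k\,g(X,X)$, and in dimension three it says that $R-2|A_{11}|\geq k$.

The bound $\lambda_1\geq nk/(n+1)$ for the sub-Laplacian was derived from \eqref{lich} by Greenleaf \cite{Gr} for $n\geq3$, by Li and Luk \cite{LL1} for $n=2$, and by Chiu \cite{Chi} for $n=1$. The equality case was settled by Chang and Chiu \cite{CC} for vanishing torsion, and in general by Li and Wang \cite{LW} and, for $n=1$, by Ivanov and Vassilev \cite{IV}. In dimension three these theorems assume that the CR-Paneitz operator is non-negative. This holds on embeddable manifolds \cite{Tak}, but fails on the Rossi spheres \cite{CCY}, which can be arbitrarily close to the standard sphere.

The non-linear inequality whose linearization is the above eigenvalue bound is
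\begin{equation}\label{sob}
\Big(\int_M|u|^{2+2/n}\,d\mu\Big)^{\frac n{n+1}}\ \leq\ \int_Mu^2\,d\mu+\frac{2(n+1)}{n^2k}\int_M|\nabla u|^2\,d\mu ,
\end{equation}
where $\mu$ is the volume measure normalized to have mass one. On the sphere it is the theorem of Jerison and Lee \cite{JL2}, for which Frank and Lieb \cite{FL} found a second proof. When the torsion vanishes, \eqref{sob} follows from \eqref{lich} by the work of X.~Wang \cite{W} and of Ma, Ou and Wu \cite{MOW}, which extends the Jerison-Lee divergence formula. The volume comparison theorems of \cite{ChY,AL} also assume vanishing torsion. We refer to the survey \cite{IV2} for the relations between the eigenvalue problem and the Yamabe problem.

In this paper we determine in all dimensions whether \eqref{lich} implies \eqref{sob}. The main result is the following.

\begin{thrm}\label{main1}
Let $(M,\theta)$ be a compact strictly pseudoconvex pseudohermitian manifold of dimension three with $R-2|A_{11}|\geq k>0$. Then
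\begin{equation}\label{sob3}
\Big(\int_Mu^4\,d\mu\Big)^{1/2}\ \leq\ \int_Mu^2\,d\mu+\frac4k\int_M|\nabla u|^2\,d\mu
\end{equation}
for every real function $u$ with $u,\nabla u\in L^2$. If equality holds for a non-constant $u$, then after a constant scaling of $\theta$ we have $k=2$, $(M,\theta)$ is the standard sphere in $\mathbb C^2$, and $u=\pm|c_0+c_1z_1+c_2z_2|^{-1}$.
\end{thrm}

Taking $u=1+\eps f$ gives $\lambda_1\geq k/2$, with no condition on the Paneitz operator. Concentrating functions give a Bishop theorem in the presence of torsion.

\begin{thrm}\label{main2}
Under the assumptions of Theorem~\ref{main1},
\[
k^2\int_M\theta\wedge d\theta\ \leq\ 16\pi^2 .
\]
Equality holds only if $(M,\theta)$ is, up to a constant scaling of $\theta$, the standard sphere.
\end{thrm}

For the first eigenvalue, dimension three is the difficult case. For the Sobolev inequality it is the only case in which the statement is true.

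\begin{thrm}\label{main3}
For every $n\geq2$ there are pseudohermitian structures on $S^{2n+1}$, arbitrarily $C^\infty$-close to the standard one, which satisfy \eqref{lich} with $k=n+1$ and violate \eqref{sob}.
\end{thrm}

The examples of Theorem~\ref{main3} do not violate the volume bound, and we leave the analogue of Theorem~\ref{main2} for $n\geq2$ open.

The proof of Theorem~\ref{main1} does not use the Jerison-Lee formula, whose torsion terms are not controlled by \eqref{lich}. We start from a Bochner formula for the indefinite operator $-\triangle+i\sqrt3\,T$, in which the Paneitz term is absent. It provides a right inverse of the divergence whose values $X$ need not be gradients, but satisfy
\[
\int_M(\dv X+|X|^2)^2\,d\mu\ \geq\ \frac k2\int_M|X|^2\,d\mu .
\]
Within this class of vector fields we solve a truncated Riccati equation, and its solution gives \eqref{sob3}. In the case of equality we follow the plan of \cite{IV,LW}: we determine the Hessian of an extremal function and then prove that the torsion vanishes. Theorem~\ref{main3} comes from explicit solutions of the linearized Bianchi identity on the sphere.

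\begin{rmrk}
Bochner formulas for complex valued functions were applied to the Kohn Laplacian in \cite{CCY}. Applying a Bochner formula to the solution of an auxiliary equation is the idea of H\"ormander's $L^2$ method. Estimating a Yamabe type constant through the square of the scalar curvature is an idea of Gursky \cite{Gu} in dimension four, which was carried over to CR three-manifolds in \cite{CY}.
\end{rmrk}

\begin{conv}\hfill
\begin{enumerate}[a)]
\item Manifolds are smooth, compact, connected and without boundary.
\item Components refer to a local unitary frame $Z_\alpha$ of $T^{1,0}M$, and repeated indices are summed. Subscripts on a function, or after a comma, are covariant derivatives. The index $0$ refers to the Reeb field $T$. For a complex function, $\bar f_1$ means $Z_1\bar f$.
\item $Vol_\theta=\theta\wedge(d\theta)^n$ and $d\mu=Vol_\theta/\int_MVol_\theta$. The norm of $L^2(\mu)$ is denoted by $\|\cdot\|$.
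\end{enumerate}
\end{conv}

\section{Pseudohermitian manifolds and the Yamabe functional}

We collect the standard facts which will be needed, in the conventions of \cite{Lee}.

\subsection{The Tanaka-Webster connection and the Ricci identities}
We have $d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}$, so for the same horizontal metric our contact form is one half of that in \cite{IV}. A real horizontal vector field $X$ is identified with the dual one-form, and
\[
|X|^2=2X_\alpha X_{\bar\alpha},\qquad \dv X=2\re X_{\alpha,\bar\alpha},\qquad \triangle f=-(f_{\alpha\bar\alpha}+f_{\bar\alpha\alpha}).
\]
The horizontal gradient is $\nabla f$. Divergences have integral zero, and a function with $\nabla f=0$ is constant. For a complex function $f$ the Ricci identities are
\begin{equation}\label{ric2}
f_{\alpha\bar\beta}-f_{\bar\beta\alpha}=i\delta_{\alpha\beta}f_0,\qquad f_{0\alpha}-f_{\alpha0}=A_{\alpha\beta}f_{\bar\beta},\qquad f_{0\bar\alpha}-f_{\bar\alpha0}=A_{\bar\alpha\bar\beta}f_{\beta},
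\end{equation}
and, in dimension three,
\begin{equation}\label{ric3}
f_{11\bar1}-f_{1\bar11}=if_{10}+Rf_1 .
\end{equation}
We write $\mathcal S^j$ for the Folland-Stein space of functions or tensors with $j$ horizontal derivatives in $L^2$. Smooth elements are dense in it. In dimension three $\mathcal S^1$ embeds continuously in $L^4$ and compactly in $L^2$, see \cite{FS,JL1}.

\subsection{The sphere and the Yamabe functional}\label{ss:sphere}
The standard sphere is $S^{2n+1}\subset\mathbb C^{n+1}$ with $\theta=i\bar\partial|z|^2$. It has $A=0$ and $R_{\alpha\bar\beta}=(n+1)\delta_{\alpha\beta}$, and for $n=1$ its volume is $4\pi^2$. Conversely, a three-manifold with $A=0$ and $R=2$ is the quotient of the standard $S^3$ by a finite subgroup of $U(2)$ acting freely \cite{Tan}.

The Yamabe functional $\mathcal Y(\theta)=\int_MR\vol\big/\big(\int_M\vol\big)^{n/(n+1)}$ satisfies \cite{JL1}
\begin{equation}\label{yam}
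\mathcal Y(u^{2/n}\theta)=\frac{\int_M\big((2+\frac2n)|\nabla u|^2+Ru^2\big)\vol}{\big(\int_M|u|^{2+2/n}\vol\big)^{n/(n+1)}} .
\end{equation}
Its value on the standard $S^3$ is $4\pi$.

\section{A Bochner formula without the Paneitz term}

In Sections 3--5 the dimension is three and \eqref{lich} holds. We put
\[
\kappa=\frac k4,\qquad \mathcal R_\pm(X)=R|X_1|^2\pm2\re\big(iA_{11}X_{\bar1}^2\big),
\]
so that
\begin{equation}\label{Rpm}
\mathcal R_\pm(X)\geq k|X_1|^2=2\kappa|X|^2 .
\end{equation}
Let $a=\sqrt3+1$ and $b=\sqrt3-1$. These numbers are chosen so that $a^2+b^2=4ab$. Define
\[
Lf=af_{1\bar1}-bf_{\bar11}=-\triangle f+i\sqrt3\,f_0 .
\]

\begin{prop}\label{p:bochner}
For a complex function $f\in\mathcal S^2$ define real horizontal vector fields $X,Y$ by
\begin{equation}\label{XY}
X_1=af_1-b\bar f_1,\qquad Y_1=af_1+b\bar f_1 .
\end{equation}
Then $\dv X=2\re Lf$ and
\begin{equation}\label{bochner}
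4\int_M|Lf|^2d\mu=\int_M\Big[|X_{1,1}|^2+|Y_{1,1}|^2+\mathcal R_+(X)+\mathcal R_-(Y)\Big]d\mu .
\end{equation}
\end{prop}

\begin{proof}
The first claim is immediate. For the second we may assume that $f$ is smooth. Integration by parts, \eqref{ric3} and \eqref{ric2} give
\begin{align*}
\int_M|f_{11}|^2d\mu&=-\int_M\big(f_{1\bar11}+if_{01}-iA_{11}f_{\bar1}+Rf_1\big)\bar f_{\bar1}\,d\mu\\
&=\int_M\Big[(f_{1\bar1}+if_0)\overline{f_{1\bar1}}+iA_{11}f_{\bar1}\bar f_{\bar1}-R|f_1|^2\Big]d\mu .
\end{align*}
Since $if_0=f_{1\bar1}-f_{\bar11}$, the real part of this identity is
\begin{equation}\label{half}
\int_M\Big[2|f_{1\bar1}|^2-\re\big(f_{\bar11}\overline{f_{1\bar1}}\big)\Big]d\mu=\int_M\Big[|f_{11}|^2+R|f_1|^2-\re\big(iA_{11}f_{\bar1}\bar f_{\bar1}\big)\Big]d\mu .
\end{equation}
The two terms containing $\re$ do not change when $f$ is replaced by $\bar f$. We add $2a^2$ times \eqref{half} for $f$ and $2b^2$ times \eqref{half} for $\bar f$. Because $a^2+b^2=4ab$, the integrand on the left becomes $4|Lf|^2$. On the right we use
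\[
2a^2|f_1|^2+2b^2|\bar f_1|^2=|X_1|^2+|Y_1|^2,\qquad 4ab\,f_{\bar1}\bar f_{\bar1}=Y_{\bar1}^2-X_{\bar1}^2,
\]
together with the analogue of the first equality for $f_{11}$ and $\bar f_{11}$. This gives \eqref{bochner}.
\end{proof}

For a real number $\alpha$ which is not an odd integer, the operator $\triangle-i\alpha T$ has a two-sided parametrix of order $-2$ in the Heisenberg calculus \cite{BG}; the model case is due to Folland and Stein \cite{FS}. In particular, $L$ is hypoelliptic and $L:\mathcal S^2\to L^2$ is Fredholm. By \eqref{Rpm} and \eqref{bochner} its kernel consists of the constants. Since $L$ is formally self-adjoint, its range consists of all functions with mean value zero.

Let $\mathcal H$ be the space of real functions in $L^2$ with mean value zero. For $\psi\in\mathcal H$ we solve
\[
2Lf=\psi
\]
and denote by $X=X(\psi)$ and $Y=Y(\psi)$ the vector fields \eqref{XY}. Then $\dv X=\psi$, and $\psi\mapsto X(\psi)$ is a bounded linear map from $\mathcal H$ to $\mathcal S^1$. It is therefore compact as a map into $L^2$.

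\section{The Riccati equation and the Sobolev inequality}

\subsection{The non-linear Bochner inequality}
For $K>0$ let
\[
h(t)=t\quad(0\leq t\leq K^2),\qquad h(t)=2K\sqrt t-K^2\quad(t\geq K^2).
\]
The function $h$ is increasing and concave, $h(t)\leq\min(t,2K\sqrt t)$, and $X\mapsto h(|X|^2)$ is Lipschitz. Treating the cases $|X|\le K$ and $|X|\geq K$ separately, we see that
\begin{equation}\label{young}
2\langle X,V\rangle-h(|X|^2)\leq|V|^2\qquad\text{if }|V|<K,
\end{equation}
with equality only for $X=V$. From now on $h$ stands for $h(|X|^2)$.

\begin{lemma}\label{l:nonlin}
For $\psi\in\mathcal H$, $X=X(\psi)$ and $0\leq s\leq1$ we have
\begin{equation}\label{nonlin}
\|\psi+sh\|^2\geq2\kappa\|X\|^2 .
\end{equation}
If equality holds with $s=1$ and $|X|\leq K$, then
\begin{equation}\label{equal}
X_{1,1}=2X_1^2,\qquad Y=0,\qquad \mathcal R_+(X)=k|X_1|^2 .
\end{equation}
\end{lemma}

\begin{proof}
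Let $m(t)=t^{-1}\int_0^th$, so that $m+tm'=h$. Since $h$ is increasing and concave with $h(0)=0$, we have $h/2\leq m\leq h$. Hence $0\leq2tm'\leq h$. With $t=|X|^2=2X_1X_{\bar1}$ we compute
\[
\dv\big(m(t)X\big)=2\re\Big[mX_{1,\bar1}+2m'\big(|X_1|^2X_{1,\bar1}+X_1^2\,\overline{X_{1,1}}\big)\Big]=h\psi+4m'\re\big(X_1^2\,\overline{X_{1,1}}\big).
\]
The right-hand side has integral zero. For $X\in\mathcal S^1\subset L^4$ this follows by smooth approximation, since $m'$ is bounded and continuous. Adding \eqref{bochner} we obtain
\[
\|\psi+sh\|^2=\int_M\Big[|X_{1,1}-4sm'X_1^2|^2+s^2\big(h^2-4t^2m'^2\big)+|Y_{1,1}|^2+\mathcal R_+(X)+\mathcal R_-(Y)\Big]d\mu .
\]
Both claims now follow from \eqref{Rpm}, since $m'=1/2$ for $t\leq K^2$.
\end{proof}

\subsection{Solution of the Riccati equation}

\begin{lemma}\label{l:riccati}
Let $v$ be a smooth real function with $\|v\|=1$. There are $\psi\in\mathcal H$ and a constant $c\geq0$ such that $X=X(\psi)$ satisfies
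\begin{equation}\label{riccati}
\dv X+h(|X|^2)=\kappa-cv^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $\psi\in\mathcal H$ put
\[
c(\psi)=\kappa-\int_Mh\,d\mu,\qquad \mathcal F(\psi)=\kappa-h-c(\psi)v^2 .
\]
Then $\mathcal F:\mathcal H\to\mathcal H$ is continuous and maps bounded sets to relatively compact sets. Suppose that $\psi=s\mathcal F(\psi)$ with $0\leq s\leq1$ and $c=c(\psi)\geq0$. Then $c\leq\kappa$ and $\psi+sh=s(\kappa-cv^2)$.

If $c=0$, then \eqref{nonlin} gives $s^2\kappa^2\geq2\kappa\int_Mh\,d\mu=2\kappa^2$, which is absurd. So $c>0$. Furthermore, $\|\psi+sh\|\leq C_1:=\kappa(1+\|v^2\|)$. By \eqref{nonlin} and $h\leq2K|X|$,
\[
\|\psi\|\leq C_1+2K\|X\|\leq C_1\big(1+2K/\sqrt{2\kappa}\big)=:C_2 .
\]
Thus none of the equations $\psi=s\mathcal F(\psi)$ has a solution on the boundary of the bounded open set
\[
\{\psi\in\mathcal H:\ c(\psi)>0,\ \|\psi\|<C_2+1\},
\]
which contains $0$. By the homotopy invariance of the Leray-Schauder degree, $\mathcal F$ has a fixed point in this set.
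\end{proof}

\subsection{Proof of the inequality \eqref{sob3}}\label{ss:proof}
Let $v$ be smooth and positive with $\|v\|=1$. Choose $K>\max|\nabla\log v|$ and take $\psi,c$ from Lemma~\ref{l:riccati}. Since $\psi$ has mean value zero and $h\leq|X|^2$, Lemma~\ref{l:nonlin} gives
\begin{equation}\label{step1}
c^2\|v^2\|^2=\|\kappa-\psi-h\|^2=\kappa^2-2\kappa\int_Mh\,d\mu+\|\psi+h\|^2\geq\kappa^2 .
\end{equation}
On the other hand, multiplying \eqref{riccati} by $v^2$ and using \eqref{young} we find
\begin{equation}\label{step2}
c\|v^2\|^2=\kappa+\int_M\big[2\langle X,\nabla\log v\rangle-h\big]v^2d\mu\leq\kappa+\|\nabla v\|^2 .
\end{equation}
As $c\geq0$, it follows that $\kappa\|v^2\|\leq\kappa+\|\nabla v\|^2$, which is \eqref{sob3} for $v$. For a smooth real $u$ we apply this to a multiple of $\sqrt{u^2+\eps}$ and let $\eps\to0$. The general case follows by density. \qed

\section{Vanishing of the torsion in the extremal cases}

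\subsection{The Hessian of an extremal function}
Put $r=R-k$, so that $r\geq2|A_{11}|$.

\begin{lemma}\label{l:hess}
Suppose that a non-constant $u$ gives equality in \eqref{sob3}. Then $u=\pm|F|^{-1}$, where $F=e^\Phi$ and $\Phi$ is a smooth complex function with
\begin{equation}\label{hess}
F_{\bar1}=0,\qquad F_{11}=0,\qquad 2iA_{11}\overline{\Phi_1}=-r\,\Phi_1 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\|u\|=1$. The function $v=|u|$ also gives equality, so it is a non-negative weak solution of $\triangle v+\kappa v=\text{const}\cdot v^3$. By \cite[Section 5]{JL1} it is smooth and positive. The function $u/v\in\mathcal S^1$ takes only the values $\pm1$, hence it is constant.

We apply Section~\ref{ss:proof} to $v$. Equality must hold in both \eqref{step1} and \eqref{step2}. The latter gives $X=\nabla\log v$, and the former then gives \eqref{equal}. In particular $\psi$ is smooth, and so is the solution of $2Lf=\psi$.

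The equation $Y=0$ says that $a\bar f+bf$ is annihilated by $Z_{\bar1}$. It also gives $X_1=2af_1$ and $(a\bar f+bf)_1=(b-a^2/b)f_1$. Hence a real multiple $\Phi$ of $a\bar f+bf$ satisfies $\Phi_{\bar1}=0$ and $\Phi_1=-2X_1$. Then $\re\Phi+\log v$ has zero horizontal gradient, and after adding a constant to $\Phi$ we have $v=|F|^{-1}$. Moreover,
\[
F_{11}=F\big(4X_1^2-2X_{1,1}\big)=0 .
\]
Finally, $r|X_1|^2+2\re(iA_{11}X_{\bar1}^2)=0$ and $r\geq2|A_{11}|$ force $2iA_{11}X_{\bar1}^2=-r|X_1|^2$. This gives the last equation in \eqref{hess}.
\end{proof}

\begin{prop}\label{p:torsion}
If \eqref{hess} has a non-constant solution, then $A=0$, $R=k$, and $2iF_0+kF$ is constant.
\end{prop}

\begin{proof}
The Ricci identities and \eqref{hess} give
\begin{equation}\label{system}
F_{11}=0,\qquad F_{1\bar1}=iF_0,\qquad 2iF_{01}=-RF_1,\qquad F_{0\bar1}=A_{\bar1\bar1}F_1 .
\end{equation}
Along any horizontal curve this is a linear homogeneous system of ordinary differential equations for $(F_1,F_0)$. Any two points are joined by such a curve and $F$ is not constant, so $F_1$ and $F_0$ have no common zero. By the second equation the set $\{F_1\neq0\}$ is dense.

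At a zero of $F_1$ we have $\Phi_1=\Phi_{11}=0$ and $\Phi_{1\bar1}=iF_0/F\neq0$. Differentiating the last equation of \eqref{hess} in the direction $Z_{\bar1}$ we conclude that
\begin{equation}\label{rzero}
r=0\quad\text{wherever}\quad F_1=0 .
\end{equation}

Let $G=2iF_0+kF$ and $\vartheta=\im\Phi$, so that $2i\vartheta_1=\Phi_1$. By \eqref{hess} and \eqref{system} we have $G_1=-rF\Phi_1$ and $G_{\bar1}=rF\overline{\Phi_1}$. Therefore
\begin{equation}\label{dG}
dG=ie^{i\vartheta}\big(-2r|F|\,d\vartheta+\nu\theta\big)
\end{equation}
for some smooth complex function $\nu$. The exterior derivative of \eqref{dG} is
\[
2\,d(r|F|)\wedge d\vartheta=d\nu\wedge\theta+\nu\,d\theta+i\nu\,d\vartheta\wedge\theta .
\]
Restricting to $\ker\theta$ shows that $\nu$ is real. The imaginary part then reads $\nu\,d\vartheta\wedge\theta=0$, so $\nu$ vanishes on the dense set $\{F_1\neq0\}$. Hence $\nu=0$ and $d(r|F|)\wedge d\vartheta=0$.

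Let $\Sigma$ be a connected component of a regular level set of $\vartheta$. We have just seen that $r|F|$ is constant on $\Sigma$. At a maximum point of $\re\Phi$ on $\Sigma$ we have $d\re\Phi=t\,d\vartheta$ with $t$ real. Evaluating on $Z_1$ gives $\Phi_1=-it\Phi_1$, so $F_1=0$ at this point. By \eqref{rzero}, $r=0$ on $\Sigma$.

The function $\vartheta$ is a submersion on $\{F_1\neq0\}$, so by Sard's theorem the union of its regular level sets is dense. Thus $r=0$ on $M$, and therefore $A=0$. By \eqref{dG}, $G$ is constant.
\end{proof}

\subsection{Proof of Theorem~\ref{main1}}
The inequality was proved in Section~\ref{ss:proof}. Suppose that there is a non-constant extremal, and scale $\theta$ so that $k=2$. By Lemma~\ref{l:hess}, Proposition~\ref{p:torsion} and Section~\ref{ss:sphere}, $M=S^3/\Gamma$. The function $F-G/2$ lifts to a non-zero CR function $\tilde F$ on $S^3$ with $T\tilde F=i\tilde F$. Such a function is a linear form. Since $\tilde F$ is invariant under $\Gamma\subset U(2)$, the group $\Gamma$ fixes a unit vector. It acts freely, so it is trivial. \qed

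\subsection{Proof of Theorem~\ref{main2}}
Let $V=\int_M\theta\wedge d\theta$ and denote by $\mathcal Y[u]$ the right-hand side of \eqref{yam}. Inequality \eqref{sob3} can be written as
\begin{equation}\label{volineq}
k\sqrt V\ \leq\ \mathcal Y[u]-\frac{\int_Mru^2\vol}{(\int_Mu^4\vol)^{1/2}} .
\end{equation}
Fix $p\in M$. We use a contact form $\theta'=\phi^2\theta$ and CR normal coordinates $(z,t)$ at $p$, see \cite{JL3} and the appendix of \cite{CMY}. Let $\Theta$, $\mathcal Z$ and $\rho$ be the contact form, the unitary frame and the homogeneous norm of the Heisenberg group. We need only the following consequences of the normalization:
\[
Z_1'=\big(1+O(\rho^3)\big)\mathcal Z+O(\rho^3)\bar{\mathcal Z}+O(\rho^4)\partial_t,\qquad Vol_{\theta'}=\big(1+O(\rho^3)\big)Vol_\Theta,\qquad R'=O(\rho).
\]
Let $U^2\Theta$ be the Cayley transform of the standard form of $S^3$, so that the Yamabe quotient of $U$ is $4\pi$. Put $U_\eps=\eps^{-1}U(z/\eps,t/\eps^2)$. This function is comparable to $\eps(\eps+\rho)^{-2}$, and
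\[
|\mathcal ZU_\eps|\leq C\eps(\eps+\rho)^{-3},\qquad|\partial_tU_\eps|\leq C\eps(\eps+\rho)^{-4}.
\]
Let $u_\eps=\phi\chi U_\eps$, where $\chi$ is a fixed cut-off function equal to one near $p$. By conformal invariance $\mathcal Y[u_\eps]$ is the quotient of $\chi U_\eps$ with respect to $\theta'$. The homogeneous dimension is four, so the errors caused by the cut-off and by the above remainders are bounded by a multiple of
\[
\eps^2+\int_0^1\Big[\frac{\eps^2\rho^3}{(\eps+\rho)^6}+\frac{\eps^2\rho}{(\eps+\rho)^4}+\frac{\eps^4\rho^3}{(\eps+\rho)^8}\Big]\rho^3d\rho=O(\eps^2).
\]
Thus $\mathcal Y[u_\eps]=4\pi+O(\eps^2)$, and $\int_Mu_\eps^4\vol$ has a positive limit. Since $r\geq0$, \eqref{volineq} gives $k\sqrt V\leq4\pi$.

If $k\sqrt V=4\pi$, then \eqref{volineq} gives $\int_Mru_\eps^2\vol=O(\eps^2)$. If $r(p)$ were positive, this integral would be at least a positive multiple of $\eps^2\log(1/\eps)$. Hence $r=0$ everywhere and $A=0$. After scaling to $k=2$ we have $M=S^3/\Gamma$ and $V=4\pi^2$, so $\Gamma$ is trivial. \qed

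\section{Counterexamples in higher dimensions}

Let $n\geq2$. We write the points of $\mathbb C^{n+1}$ as $(z,w)\in\mathbb C^n\times\mathbb C$ and use deformations of the sphere which are invariant under $U(n)$. They are described by functions of $w$ on the closed unit disc $D$. Put
\[
N=1-|w|^2,\qquad E=w\partial_w+\bar w\partial_{\bar w},\qquad\Omega=i(w\partial_w-\bar w\partial_{\bar w}).
\]
A function $H$ on $D$ will be called \emph{symmetric} if $H(\bar w)=\overline{H(w)}$. If $H$ is smooth and symmetric, then $\im H$ has mean value zero on each circle about the origin. Hence the equation
\begin{equation}\label{angular}
\Omega Q=\im H
\end{equation}
has the smooth real solution $Q(w)=\frac1{2\pi}\int_0^{2\pi}t\,\im H(e^{it}w)\,dt$.

\subsection{The linearized Bianchi identity}
For real $\psi,\sigma\in C^\infty(D)$, extended smoothly beyond $D$, let $\varphi=|w|^2-1+\eps\psi$ and
\begin{equation}\label{family}
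M_\eps=\{|z|^2+\varphi(w)=0\},\qquad\theta_\eps=e^{\eps\sigma}\,i\bar\partial\big(|z|^2+\varphi\big).
\end{equation}
A dot denotes the derivative at $\eps=0$. The two tensors in the next lemma vanish at $\eps=0$, so their derivatives do not depend on how $M_\eps$ is identified with the sphere.

\begin{lemma}\label{l:real}
For the family \eqref{family} we have
\begin{equation}\label{pqt}
\big(R_{\alpha\bar\beta}-(n+1)\delta_{\alpha\beta}\big)^{\textstyle\cdot}=p\,\delta_{\alpha\beta}+q\,w_\alpha\bar w_{\bar\beta},\qquad i\dot A_{\alpha\beta}=\tau\,w_\alpha w_\beta,
\end{equation}
where $p,q,\tau\in C^\infty(D)$, the functions $p,q$ are real, and
\begin{equation}\label{B1}
N\tau_{\bar w}-(n+1)w\tau=p_w+\bar wq .
\end{equation}
Conversely, every such solution of \eqref{B1} with symmetric $\tau$ comes from a family \eqref{family}.
\end{lemma}

\begin{proof}
Put $j=E\psi-\psi+N\psi_{w\bar w}$, so that $j_w=w\psi_{ww}+N\psi_{ww\bar w}$ and $j_{w\bar w}=N\psi_{ww\bar w\bar w}$. We claim that
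\begin{equation}\label{formulas}
\begin{gathered}
p=(n+1)(\psi_{w\bar w}-j+E\sigma-\sigma)-N\sigma_{w\bar w},\qquad q=-\big(j+(n+2)\sigma\big)_{w\bar w},\\
\tau=(\psi-\bar w\psi_{\bar w}-\sigma)_{ww}.
\end{gathered}
\end{equation}
By linearity we may treat $\sigma$ and $\psi$ separately.

Let $\psi=0$. By the transformation laws in \cite{Lee}, the left-hand sides of \eqref{pqt} are
\[
-\tfrac{n+2}2(\sigma_{\alpha\bar\beta}+\sigma_{\bar\beta\alpha})+\big(\tfrac12\triangle\sigma-(n+1)\sigma\big)\delta_{\alpha\beta}\qquad\text{and}\qquad-\sigma_{\alpha\beta}.
\]
On the sphere $w_{\alpha\beta}=0$, $w_{\alpha\bar\beta}=-w\delta_{\alpha\beta}$ and $w_\alpha\bar w_{\bar\alpha}=N$. This gives \eqref{formulas}.

Let $\sigma=0$. The Fefferman determinant of $|z|^2+\varphi$ is $J=|\varphi_w|^2-\varphi\varphi_{w\bar w}=1+\eps j+O(\eps^2)$, and the determinant of its complex Hessian is $\varphi_{w\bar w}$. The formula of Li and Luk \cite{LL2} for the Ricci tensor of a hypersurface reads
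\[
R_{\alpha\bar\beta}=-(\log J)_{w\bar w}\,w_\alpha\bar w_{\bar\beta}+(n+1)J^{-1}\varphi_{w\bar w}\,\delta_{\alpha\beta},
\]
which gives $p$ and $q$. By $U(n)$-invariance, $A_{\alpha\beta}$ is a multiple of $w_\alpha w_\beta$ where $z\neq0$. We have $w_0=i\varphi_{\bar w}/J$, while $w_{0\bar\alpha}=A_{\bar\alpha\bar\beta}w_\beta$ by \eqref{ric2}. Hence
\[
N\tau=(\psi_w-\bar wj)_w=N(\psi_{ww}-\bar w\psi_{ww\bar w}).
\]
This proves \eqref{formulas}, and \eqref{B1} follows by substitution.

For the converse, solve $H_{ww}=\tau$ smoothly on $D$ using the Cauchy transform twice. Averaging $H$ with $\overline{H(\bar w)}$ makes it symmetric. By \eqref{angular} there is a real $\psi$ with $\Omega\psi=-2\im H$, and then $\sigma=\psi-\bar w\psi_{\bar w}-H$ is real. Subtracting the triple produced by $(\psi,\sigma)$ we reduce to the case $\tau=0$.

In this case \eqref{B1} shows that $p$ is a smooth function of $s=|w|^2$ and that $p$ determines $q$. The pairs $(\psi,\sigma)=(0,1)$ and $(0,s)$ have $\tau=0$, with $p=-(n+1)$ and $p=(n+2)s-1$ respectively. Subtracting a combination of them we arrange that $p(0)=0$ and $\int_0^1(1-s)^np\,ds=0$. Then
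\[
m(s)=(1-s)^{-n-1}\int_0^s(1-t)^np(t)\,dt
\]
is smooth on $[0,1]$ and is $O(s^2)$. Choose a smooth $\psi(s)$ with $s^2\psi''=m$ and put $\sigma=\psi-s\psi'$. By \eqref{formulas} this pair has $\tau=0$, and its first component is $(1-s)m'-(n+1)m=p$.
\end{proof}

We pass to the variables
\[
P=Np,\qquad r=p+Nq,\qquad\beta=(n+1)N\tau,
\]
in which \eqref{B1} becomes
\begin{equation}\label{B2}
N\beta_{\bar w}-nw\beta=(n+1)(P_w+\bar wr).
\end{equation}
For $k=n+1$, the derivative of the difference of the two sides of \eqref{lich} is
\[
p\Big(|Z|^2-\frac{|Zw|^2}N\Big)+\frac{r|Zw|^2+\re\big(\beta(Zw)^2\big)}N
\]
where $N>0$, and it is $p|Z|^2$ where $N=0$. Since $|Zw|^2\leq N|Z|^2$, condition \eqref{lich} holds for small $\eps>0$ provided that
\begin{equation}\label{pos}
p>0\quad\text{and}\quad r>|\beta|\qquad\text{on }D .
\end{equation}
The derivative of the scalar curvature is given by
\[
N\dot R=S:=(n-1)P+Nr .
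\]

\subsection{The first variation of the Sobolev quotient}
Let $\mathcal Q_\eps[u]$ be the right-hand side of \eqref{yam} on $M_\eps$, with $R$ replaced by the constant $n(n+1)$. Inequality \eqref{sob} with $k=n+1$ says that $\mathcal Q_\eps[u]\geq\mathcal Q_\eps[1]$. For $x>1$ we write
\[
w+x=\varrho e^{i\vartheta},\qquad u=\Big(\frac{x^2-1}{\varrho^2}\Big)^{n/2}.
\]
The form $u^{2/n}\theta_0$ is the pull-back of $\theta_0$ by a CR automorphism of the sphere. In particular the two forms have the same volume and $\mathcal Q_0[u]=\mathcal Q_0[1]$.

By Gray's theorem we identify $M_\eps$ with the sphere so that the contact distribution is fixed. A structure with zero torsion and constant scalar curvature is a critical point of $\mathcal Y$ for variations of the contact form, by \eqref{yam}. It is also critical for variations of the complex structure with a fixed contact form \cite{BP}. Thus $\mathcal Y(\theta_\eps)$ and $\mathcal Y(u^{2/n}\theta_\eps)$ both have derivative zero at $\eps=0$. It follows that the derivative of $\mathcal Q_\eps[u]-\mathcal Q_\eps[1]$ is a positive multiple of $\int\dot R\,(1-u^2)\,d\mu$.

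The image of $\mu$ on $D$ has density proportional to $N^{n-1}$. Let $\lambda$ be the probability measure on $D$ with density proportional to $N^{n-2}$, and let $\iota$ be the inversion $(\varrho,\vartheta)\mapsto((x^2-1)/\varrho,\vartheta)$. The function
\begin{equation}\label{Nrho}
N/\varrho=2x\cos\vartheta-\varrho-(x^2-1)/\varrho
\end{equation}
is invariant under $\iota$. Hence $\iota$ preserves $D$ and $\iota^*\lambda=u^2\lambda$. We conclude that
\begin{equation}\label{ell}
\big(\mathcal Q_\eps[u]-\mathcal Q_\eps[1]\big)^{\textstyle\cdot}=c_n\,\ell(P,r,\beta),\qquad\ell(P,r,\beta):=\int_D(S-S\circ\iota)\,d\lambda,
\end{equation}
with $c_n>0$.

\subsection{Singular solutions of the Bianchi identity}
We first allow $P$ and $\beta$ to be non-zero on $\partial D$. This corresponds to deformations which are singular along the circle $z=0$.

\begin{lemma}\label{l:sing}
For $x>1$ close to $1$ there is a solution $(P,r,\beta)$ of \eqref{B2}, smooth on $D$ and with symmetric $\beta$, such that $P>0$, $r>|\beta|$ and $\ell(P,r,\beta)<0$.
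\end{lemma}

\begin{proof}
Direct differentiation shows that the following triples solve \eqref{B2}:
\begin{align*}
\Xi_0:&\quad P=\frac{N/\varrho+4nx\cos\vartheta}{n+1},&&r=\frac1\varrho,&&\beta=-\frac{e^{-2i\vartheta}}\varrho,\\
\Xi_1:&\quad P=x^2N+\frac{nx^2\re w^2-N-\frac12N^2}{n+1},&&r=x^2-|w|^2,&&\beta=\bar w^2-x^2,\\
\Xi_2:&\quad P=N,&&r=1,&&\beta=0 .
\end{align*}
For $\Xi_0$ the function $S$ is a linear combination of $N/\varrho$ and $\cos\vartheta$. By \eqref{Nrho}, $\ell(\Xi_0)=0$.

For $\Xi_1$ the function $S$ converges uniformly, as $x\to1$, to
\[
S_1=\frac{n(n-1)}{n+1}\big(\re w^2+N\big)+\frac{n+3}{2(n+1)}N^2,
\]
while $\iota(w)\to-1$ for every interior point $w$. The $\lambda$-integrals of $\re w^2$, $N$ and $N^2$ are $0$, $\frac{n-1}n$ and $\frac{n-1}{n+1}$. Therefore
\[
\lim_{x\to1}\ell(\Xi_1)=\int_DS_1\,d\lambda-S_1(-1)=-\frac{(n-1)^2}{2(n+1)^2}<0 .
\]
Fix $x>1$ with $\ell(\Xi_1)<0$.

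For $\Xi_0+t\Xi_1$ we have $\beta e^{2i\vartheta}=-r-2itx\im w$, and $r$ has a uniform positive lower bound for small $t$. Hence $|\beta|<r+Ct^2$ for small $t>0$, with $C$ independent of $t$. The triple $\Xi_0+t\Xi_1+Ct^2\Xi_2$ then satisfies $r>|\beta|$, and its value of $\ell$ is $t\ell(\Xi_1)+O(t^2)$. This is negative for small $t>0$. Finally we add a large constant to $P$, which affects neither \eqref{B2} nor $\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{main3}}
It remains to remove the singularity of the solution $(P,r,\beta)$ of Lemma~\ref{l:sing}. Let $0<\delta<1/4$ and $\chi=\chi_0(N/\delta)$, where $\chi_0$ is smooth, takes values in $[0,1]$, vanishes on $[0,1]$ and equals one on $[2,\infty)$. A prime denotes $d/dN$.

By \eqref{angular} there is a smooth real $Q$ with $(n+1)\Omega Q=2\im(w^2\beta)$. Equivalently, the function $B=wQ_w+w^2\beta/(n+1)$ is real. For a constant $K>0$ put
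\begin{align*}
\beta_\delta&=\chi\beta,\\
P_\delta&=\chi P+N\chi'Q+\frac{KN}{N+\delta},\\
r_\delta&=\chi r+\Big[\chi'P+(N\chi')'Q-\frac{N\chi'B}{|w|^2}\Big]+\frac{K\delta}{(N+\delta)^2}.
\end{align*}
Substitution shows that this triple solves \eqref{B2}. The corresponding functions $p,q,\tau$ are smooth on $D$, because for $N\leq\delta$ they equal $K/(N+\delta)$, $-K/(N+\delta)^2$ and $0$. The function $\tau$ is symmetric.

The term $N\chi'Q$ is $O(1)$ and the bracket in $r_\delta$ is $O(1/\delta)$. Both are supported in $\{\delta\leq N\leq2\delta\}$, where the terms containing $K$ are at least $K/2$ and $K/(9\delta)$. We can therefore fix $K$, independently of $\delta$, so that \eqref{pos} holds.

As $\delta\to0$, the functions $(n-1)P_\delta+Nr_\delta$ stay uniformly bounded and converge to $S+(n-1)K$ in the interior of $D$. By dominated convergence,
\[
\ell(P_\delta,r_\delta,\beta_\delta)\longrightarrow\ell(P,r,\beta)<0 .
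\]
Fix $\delta$ for which the left-hand side is negative, and take the family \eqref{family} provided by Lemma~\ref{l:real}. For all small $\eps>0$ it satisfies \eqref{lich} with $k=n+1$, by \eqref{pos}. By \eqref{ell} we have $\mathcal Q_\eps[u]<\mathcal Q_\eps[1]$, so \eqref{sob} fails. \qed

\end{document}
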